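\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\ff}{\mathbf f}
\newcommand{\YY}{\mathbf Y}
\newcommand{\LL}{\mathbf L}
\newcommand{\ba}{\mathbf a}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Retracting onto commuting diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

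\begin{document}
\maketitle

\begin{abstract}
We show that the commuting $d$-tuples of smooth diffeomorphisms of the interval form a retract of the space of all $d$-tuples. The space of smooth $\Z^d$ actions on the interval is therefore contractible and locally contractible, and we give an application to foliations.
\end{abstract}

\subsection*{Introduction}

Our subject is the topology of the space of smooth actions of $\Z^d$ on $I=[0,1]$. Let $\cD$ be the group of orientation preserving $C^\infty$ diffeomorphisms of $I$, with the $C^\infty$ topology. An action is a point of
\[
\cC=\{\ff=(f_1,\dots,f_d)\in\cD^d:\ f_i\circ f_j=f_j\circ f_i \text{ for all } i,j\}.
\]

The set $\cD^d$ is convex, but commutation is a very rigid condition. Consider an interval bounded by consecutive points at which the action is infinitely tangent to the identity. By results of Kopell, Szekeres and Takens \cite{Ko,Sz,Ta}, the action on it is either cyclic or contained in a $C^1$ flow (see \cite{BE}). The flow need not be $C^2$ \cite{Se,E2}. There may be infinitely many such intervals, and a small perturbation can merge them, split them, or change their type.

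A natural problem is to find the homotopy type of the space of actions. For actions by homeomorphisms, the Alexander trick shows that it is contractible. Eynard-Bontemps and Navas \cite{EN} prove that in the differentiable classes no such contraction can come from homomorphisms of the diffeomorphism group. They point out that contractibility is unknown already in class $C^1$, and for the circle they ask about the homotopy type in every higher regularity.

The published results that we know of in the differentiable classes all concern components. The space of actions on $I$ is path-connected in class $C^1$ \cite{Na}, and in the $C^{1+ac}$ and real analytic classes \cite{EN}. It is connected in class $C^2$ \cite{EN} and, by a theorem of Bonatti and Eynard-Bontemps \cite{BE}, in class $C^\infty$.

We determine the homotopy type in the smooth case, both globally and locally.

\begin{theorem}\label{t1}
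For every $d\geq1$ there is a continuous map $\mathcal R:\cD^d\to\cC$ whose restriction to $\cC$ is the identity. Hence $\cC$ is an absolute retract. In particular it is contractible and locally contractible.
\end{theorem}

\head{Families of actions.} Every continuous family of actions parametrized by a closed subset of a metric space thus extends to the whole space. Moreover, $s\mapsto\mathcal R((1-s)\ff+s\mathbf g)$ joins any two actions by a path that depends continuously on its endpoints and is constant when they coincide. The existence of a path for each single pair, which is asked in \cite{E1,EN}, is the case without parameters.

\head{Fixed points.} The contraction can be chosen so as to respect fixed points. This gives the contractibility of the subspaces defined by the usual boundary conditions.

\begin{theorem}\label{t2}
There is a homotopy $H_s:\cC\to\cC$ from the identity map to the constant map $(\id,\dots,\id)$ with the following property. A common fixed point of $\ff$ is a common fixed point of every $H_s(\ff)$, and if $\ff$ is infinitely tangent to the identity at that point, so is every $H_s(\ff)$.
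\end{theorem}

\head{Finite regularity and the circle.} The proof uses derivatives of all orders, and it uses the existence of common fixed points. It does not settle the corresponding questions in class $C^r$ with $r<\infty$, nor on the circle.

\head{Application to foliations.} Actions of $\Z^2$ on $I$ arise as holonomies near toric leaves, and this is the reason for their role in the deformation theory of foliations of $3$-manifolds \cite{E1}. We obtain the following.

\begin{theorem}\label{t3}
The space of smooth codimension one foliations of $\T^d\times I$ that are tangent to the boundary and transverse to the factor $I$ is contractible, for the $C^\infty$ topology on hyperplane fields.
\end{theorem}

\head{Main novelties and outline of the proof.} We adapt the cheap trick of \cite{FK,AFK}, in the smooth form given by Argentieri and Fayad \cite{AF}. They conjugate an iterate of a quasi-periodic cocycle pointwise, as if the base rotation were the identity. The error gains a factor equal to the displacement in the base, and the step can be repeated without solving any cohomological equation. Commutation then carries the result back to the original cocycle.

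Here the small parameter is the displacement $u(x)=f(x)-x$, which depends on the point. We look for a vector field along which $f$ takes time one. Each pointwise correction gains a factor $u(x)$, and we get a smooth field that solves the problem up to $O(|u|^\infty)$. Commutation shows that the same field serves for the other generators. Thus every action is, up to such an error, the time-one map of $d$ commuting smooth fields that depend continuously on the action. Formal embeddings in flows are classical at a single fixed point \cite{Ta} and for holomorphic unfoldings \cite{Ri}. What we need is an estimate that is uniform over all fixed points and over compact families.

The second point is the removal of the error. Approximating one action by actions that are piecewise cyclic or contained in smooth flows is the idea of \cite{BE}. To treat all actions at once, we must not use the Szekeres field in the construction, since it is determined by the ends of an interval and jumps when a fixed point disappears. We use instead local formulas that depend on a scale $\Lambda$. If the direction of the action is not resonant at that scale, an element with a small translation number provides a vector field. If it is resonant, we move the direction to the nearby rational one and keep a single generator. These formulas produce exactly commuting maps even from maps that do not commute, which is why we obtain a retraction. The Szekeres field appears only in the estimates.

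\head{Plan of the paper.} Section \ref{s2} states the main approximation step, Proposition \ref{p1}, and derives the three theorems from it. The cheap trick is in Section \ref{s3}, and the passage from one generator to the whole action is in Section \ref{s4}. Proposition \ref{p1} is proved in Section \ref{s5}. The Appendix contains two elementary estimates and the facts that we need on commuting vector fields.

\section{Notations and definitions}\label{s1}

We assume $d\ge2$, since $\cC=\cD$ when $d=1$. We write $D=d/dx$, and $\|\cdot\|_k$ for the $C^k$ norm. Vectors carry the Euclidean norm. We fix a smooth function $\varrho:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

Let $\cX$ be the space of smooth functions on $I$ that vanish at $0$ and $1$, viewed as vector fields. The time-one map of $Y\in\cX$ is $\exp Y$. We set
\[
\cV=\{\YY\in\cX^d:\ Y_iDY_j=Y_jDY_i\text{ for all }i,j\},
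\]
so that $\exp\YY=(\exp Y_1,\dots,\exp Y_d)\in\cC$ for $\YY\in\cV$. On a component $J$ of $\{\YY\ne0\}$ we can write $\YY=\tau Y$, with $Y=|\YY|$ and a constant unit vector $\tau$, the \emph{direction} of $\YY$ on $J$. A function is \emph{flat} at a point if it vanishes there with all its derivatives. For $\ff\in\cD^d$ and $\gamma\in\Z^d$ we put $f^\gamma=f_1^{\gamma_1}\circ\dots\circ f_d^{\gamma_d}$.

The constants $C,C_k,\dots$ are uniform when the diffeomorphisms or fields under study vary in a compact set. They never depend on the point, on the interval $J$, or on the scale $\Lambda$. We write $F=O(M\mu^\infty)$ if $|F|\le C_NM\mu^N$ pointwise for every $N$.

Let $Y\in\cX$ and let $J$ be a component of $\{Y\neq0\}$. A \emph{time coordinate} of $Y$ is a primitive $t:J\to\R$ of $dx/Y$. It is a diffeomorphism. We write
\[
\partial=\frac{d}{dt}=YD,\qquad [F]_k=\max_{l\le k}\ \sup_J|\partial^lF|.
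\]
By induction on $k$,
\begin{equation}\label{time}
[F]_k\le C_k\|F\|_k,\qquad [\partial\log|Y|]_k\le C_k,\qquad |D^kF|\le C_k|Y|^{-k}\max_{l\le k}|\partial^lF|.
\end{equation}
In particular, $Y$ takes comparable values at points that are a bounded time apart. We will use this without comment.

AR and ANR stand for absolute retract and absolute neighborhood retract, in the class of metrizable spaces. We use the following standard facts \cite{Hu}. Convex subsets of Fr\'echet spaces are ARs, and their open subsets are ANRs. A contractible ANR is an AR. A continuous map from a closed subset of a metrizable space to an AR extends to the whole space.

\section{Main approximation step}\label{s2}

We now state the proposition that contains the construction, and explain how the theorems follow from it.

\begin{proposition}\label{p1}
There are a constant $\Lambda_0$, an open set $\cA\subset\cD^d\times\cV\times[\Lambda_0,\infty)$, and continuous maps
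\[
\cC\ni\ff\mapsto\YY_\ff\in\cV,\qquad \cV\times[\Lambda_0,\infty)\ni(\YY,\Lambda)\mapsto\YY^\Lambda\in\cV,\qquad R:\cA\times[0,1]\to\cC,
\]
with the following properties.
\begin{enumerate}
\item[(i)] The field $\YY_\ff$ vanishes at the common fixed points of $\ff$, and it is flat wherever all the $f_i-\id$ are flat. Moreover $|D^k\YY^\Lambda|\le2|D^k\YY|$ pointwise, for all $k$.
\item[(ii)] $R(\ff,\YY,\Lambda,s)$ equals $\exp\YY^\Lambda$ near the zeros of $\YY$, and on all of $I$ if $s=0$.
\item[(iii)] For each compact $\cK\subset\cC$ there is $\Lambda_\cK$ such that, for $\ff\in\cK$ and $\Lambda\ge\Lambda_\cK$, we have $(\ff,\YY_\ff,\Lambda)\in\cA$ and
\[
\|R(\ff,\YY_\ff,\Lambda,1)-\ff\|_k\le C_k\Lambda^{-1/2}\qquad\text{for all }k.
\]
\end{enumerate}
\end{proposition}

We will also use a form of Hanner's domination criterion \cite[Theorem 7.2]{Ha} (see also \cite[Chapter IV]{Hu}).

\head{Hanner's criterion.} \emph{Let $X$ be a subset of a separable ANR $M$. Suppose that for each $n$ there are an open set $\cO_n$ of $M$ containing $X$, a continuous map $R_n:\cO_n\to X$, and a homotopy $G_n:X\times[0,1]\to X$ from the identity to $R_n|_X$. Suppose that $G_n(x,s)\to x$ as $n\to\infty$, uniformly in $s$ and in $x$ on compact subsets of $X$. Then $X$ is an ANR.}

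\head{Proof of Theorem \ref{t2}.} The threshold in (iii) is bounded on compact sets, hence locally bounded. So there is a continuous function $\Lambda(\cdot):\cD^d\to[\Lambda_0,\infty)$ such that $(\ff,\YY_\ff,\Lambda)\in\cA$ whenever $\ff\in\cC$ and $\Lambda\ge\Lambda(\ff)$. For $n\geq1$ and $\ff\in\cC$, put
\[
G_n(\ff,s)=R\big(\ff,\YY_\ff,\Lambda(\ff)+n/s,1\big)\quad(0<s\le1),\qquad G_n(\ff,0)=\ff.
\]
By (iii), $G_n$ is continuous, and $G_n(\ff,s)\to\ff$ as $n\to\infty$, uniformly in $s$ and on compact sets.

The contraction has three stages. We first follow $G_1$. Next we let the last argument of $R$ decrease from $1$ to $0$. By (ii) we arrive at $\exp\mathbf W$, where $\mathbf W=\YY_\ff^{\Lambda(\ff)+1}$. Finally we follow $\exp(s\mathbf W)$ down to $s=0$. The statement on fixed points comes from (i) and (ii). \qed

\head{Proof of Theorem \ref{t1}.} The space $\cV$ is an AR by Lemma \ref{lV} of the Appendix, and $\cC$ is closed in $\cD^d$. Hence $\ff\mapsto\YY_\ff$ extends to a continuous map $\cD^d\to\cV$. The set
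\[
\cO_n=\{\ff\in\cD^d:\ (\ff,\YY_\ff,\Lambda(\ff)+n)\in\cA\}
\]
is open and contains $\cC$. The map $R_n(\ff)=R(\ff,\YY_\ff,\Lambda(\ff)+n,1)$ sends it continuously to $\cC$. Hanner's criterion, with the homotopies $G_n$ above, shows that $\cC$ is an ANR. By Theorem \ref{t2} it is an AR, so the identity of $\cC$ extends to a continuous map $\cD^d\to\cC$. \qed

\head{Proof of Theorem \ref{t3}.} Lift a foliation to $\R^d\times I$, and write the leaf through $(0,x)$ as the graph of $y\mapsto P_y(x)$. This identifies our space with the space of smooth families $(P_y)_{y\in\R^d}$ in $\cD$ such that $P_0=\id$ and $P_{y+\gamma}=P_y\circ P_\gamma$ for $\gamma\in\Z^d$. The holonomy map $P\mapsto(P_{e_1},\dots,P_{e_d})\in\cC$ has convex fibers. It has the continuous section
\[
P_y=\sum_{\gamma\in\Z^d}\phi(y-\gamma)f^\gamma,
\]
where $\phi\ge0$ is smooth, supported in $(-1,1)^d$, and $\sum_\gamma\phi(\cdot-\gamma)=1$. Linear interpolation in the fibers shows that the holonomy map is a homotopy equivalence. \qed

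\section{The cheap trick}\label{s3}

Here we deal with one diffeomorphism $f\in\cD$, and we write $u=f-\id$. We want to establish the following.

\begin{proposition}\label{p2}
There is a continuous map $\cD\ni f\mapsto w_f\in C^\infty(I)$, with $w_f>0$, such that the field $\ell(f)=u/w_f$ satisfies
\[
\int_x^{f(x)}\frac{dy}{\ell(f)(y)}=1+O(|u(x)|^\infty)\qquad\text{whenever }u(x)\ne0.
\]
\end{proposition}

For $s\in[0,1]$ put $x_s=x+su(x)$. Then $u(x_s)=\kappa(x,s)u(x)$, where
\[
\kappa(x,s)=1-s+s\int_0^1Df(x+rsu(x))\,dr
\]
is smooth and positive. Define
\[
\cL_fv(x)=\int_0^1\frac{v(x_s)}{\kappa(x,s)}\,ds,\qquad \kappa_k(x)=\int_0^1\kappa(x,s)^{k-1}ds>0.
\]
If $u(x)\ne0$, then $\cL_fv(x)=\int_x^{f(x)}v(y)\,dy/u(y)$. So we have to solve $\cL_fw=1$ approximately. The first lemma says that, up to one more power of $u$, the operator $\cL_f$ is a multiplication.

\begin{lemma}\label{l1}
For $k\ge0$,
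\[
\cL_f(u^kv)=\kappa_ku^kv+u^{k+1}T_kv,
\]
where $T_kv$ depends continuously on $(f,v)$. On every $f$-invariant interval $J$, we have $\|T_kv\|_{C^m(J)}\le C_{k,m}\|v\|_{C^{m+1}(J)}$.
\end{lemma}

\begin{proof}
We have $\cL_f(u^kv)=u^k\int_0^1\kappa^{k-1}v(x_s)\,ds$. Now write $v(x_s)=v(x)+su(x)\int_0^1Dv(x+rsu(x))\,dr$.
\end{proof}

The same computation gives uniqueness of approximate solutions.

\begin{lemma}\label{l2}
Let $J$ be an $f$-invariant interval, and let $\mu>0$ be a function on $J$ with $|u|\le C\mu$ and $\mu(x_s)\le C\mu(x)$. If $\|v\|_{C^k(J)}\le C_k$ for all $k$ and $\cL_fv=O(\mu^\infty)$ on $J$, then $v=O(\mu^\infty)$ on $J$.
\end{lemma}

\begin{proof}
Put $v^{(0)}=v$ and $v^{(k+1)}=v^{(k)}-\kappa_k^{-1}\cL_fv^{(k)}$. By Lemma \ref{l1}, $v^{(k)}$ is the product of $u^k$ and a function with bounded derivatives of all orders. The operator $\cL_f$ preserves the bound $O(\mu^\infty)$, so $\cL_fv^{(k)}=O(\mu^\infty)$ by induction on $k$. Therefore $v=v^{(N)}+\sum_{k<N}\kappa_k^{-1}\cL_fv^{(k)}=O(\mu^N)$.
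\end{proof}

\head{Proof of Proposition \ref{p2}.} Let $v_0=1/\kappa_0$ and $v_{k+1}=-T_kv_k/\kappa_{k+1}$. These functions depend continuously on $f$. By Lemma \ref{l1} and induction,
\begin{equation}\label{formal}
\cL_f\Big(\sum_{k<N}v_ku^k\Big)=1-\kappa_Nv_Nu^N.
\end{equation}
We sum the series by Borel's method. For $k\geq1$ and $M\geq1$, the function $v_k(x)z^k\varrho(M^2z^2-1)$ has norm at most $B_k\|v_k\|_k/M$ in $C^{k-1}(I\times\R)$, with $B_k$ universal. Take $M_k=1+2^{k+1}B_k\|v_k\|_k/\min v_0$, and set
\[
W(x,z)=v_0(x)+\sum_{k\ge1}v_k(x)z^k\varrho(M_k^2z^2-1).
\]
Then $W$ is smooth, depends continuously on $f$, and satisfies $W\ge v_0/2$. Its Taylor series at $z=0$ is $\sum v_kz^k$. So $w_f(x)=W(x,u(x))$ differs from $\sum_{k<N}v_ku^k$ by $O(|u|^N)$, and \eqref{formal} gives $\cL_fw_f=1+O(|u|^\infty)$. \qed

\section{Going from one generator to the whole action}\label{s4}

The purpose of this section is to construct the field $\YY_\ff$. For $\ff\in\cC$, let $U$ be the complement of the set of common fixed points.

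\begin{proposition}\label{p3}
There is a continuous map $\cC\ni\ff\mapsto\YY_\ff\in\cV$ such that $\{\YY_\ff\neq0\}=U$, and $\YY_\ff$ is flat wherever all the $f_i-\id$ are flat. On a component $J$ of $U$, write $\YY_\ff=\tau Y$ and let $t$ be a time coordinate of $Y$. Then:
\begin{enumerate}
\item[(a)] $t\circ f_i-t=\tau_i+O(Y^\infty)$ for every $i$;
\item[(b)] there is an increasing diffeomorphism $\Phi:J\to\R$ with $\Phi\circ f_i=\Phi+\tau_i$ for every $i$, and $[\log\partial\Phi]_k\le C_k$ for every $k$.
\end{enumerate}
\end{proposition}

Recall Kopell's lemma \cite{Ko}: if two increasing $C^2$ diffeomorphisms of a compact interval commute, the first has no interior fixed point and the second has one, then the second is the identity.

Fix a component $J$ of $U$, and suppose that $f^\gamma$ fixes a point $x\in J$. Some $f_i$ moves $x$. The map $f^\gamma$ fixes the $f_i$-orbit of $x$, hence the endpoints of the component of $\{f_i\neq\id\}$ that contains $x$. By Kopell's lemma it is the identity on this component. So the fixed set of $f^\gamma$ is open and closed in $J$, and $f^\gamma=\id$ on $J$.

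It follows that the restrictions of the $f^\gamma$ to $J$ are totally ordered. We can therefore choose a generator $f=f_j$ such that every $f_i(x)$ lies between $f^{-1}(x)$ and $f(x)$, for all $x\in J$. Put
\[
u=f-\id,\qquad w=w_f,\qquad V=\ell(f),\qquad \omega=dx/V.
\]
In the next two lemmas, $t$, $\partial$ and $[\cdot]_k$ refer to $V$ on $J$. Note that $|V|$ and $|u|$ are comparable, and that each $f_i$ moves points by a bounded time.

\begin{lemma}\label{l3}
There are a diffeomorphism $\Phi_0:J\to\R$ with $\partial\Phi_0=e^\psi$ and $[\psi]_k\le C_k$, and numbers $a_i\in[-1,1]$ with $a_j=1$, such that
\[
\Phi_0\circ f_i=\Phi_0+a_i,\qquad t\circ f_i-t=a_i+O(|u|^\infty).
\]
\end{lemma}

\begin{proof}
Let $g$ be one of the generators. Commutation gives
\[
u\circ g=g\circ f-g=u\int_0^1Dg(x_s)\,ds.
\]
Hence $g^*\omega=\tilde w\,dx/u$, where $\tilde w=(w\circ g)\,Dg/\int_0^1Dg(x_s)\,ds$ is positive and smooth on $I$, with uniform bounds. Using commutation again,
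\[
\cL_f\tilde w(x)=\int_x^{f(x)}g^*\omega=\int_{g(x)}^{f(g(x))}\omega=1+O(|u(x)|^\infty).
\]
Lemma \ref{l2} applied to $\tilde w-w$ shows that $\zeta_g=\log(\tilde w/w)$ is $O(|u|^\infty)$. By Lemma \ref{lint} of the Appendix,
\begin{equation}\label{zeta}
g^*\omega=e^{\zeta_g}\omega,\qquad \partial^k\zeta_g=O(|u|^\infty)\quad\text{for all }k.
\end{equation}

We now follow Szekeres \cite{Sz}. We have $(f^n)^*\omega=e^{\psi_n}\omega$ with $\psi_n=\sum_{m<n}\zeta_f\circ f^m$, and $\sum_{m}|u\circ f^m|\le1$. So the $\psi_n$ are uniformly bounded. Suppose that $[\psi_n]_{k-1}\le C_{k-1}$ for all $n$. Then the time derivatives of $t\circ f^m$ of orders $1,\dots,k$ are bounded. Thus $|\partial^k(\zeta_f\circ f^m)|\le C_k|u\circ f^m|$, and $[\psi_n]_k\le C_k$. Consequently $\psi_n$ converges, with all its derivatives and locally uniformly, to a function $\psi$ with $[\psi]_k\le C_k$.

The form $\Omega=e^\psi\omega$ is invariant under every generator $g$, because $g^*(f^n)^*\omega=e^{\zeta_g\circ f^n}(f^n)^*\omega$ and $\zeta_g\circ f^n\to0$. If $\Phi_0$ is a primitive of $\Omega$, then $\Phi_0\circ f_i-\Phi_0$ is a constant $a_i$. We have $a_j=\lim_n\cL_fw(f^n(x))=1$, and $|a_i|\le1$ by the choice of $f$.

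Finally, let $\Psi=t\circ\Phi_0^{-1}$ and $y=\Phi_0(x)$, and consider the identity
\[
\int_y^{y+1}\big(\Psi(z+a_i)-\Psi(z)\big)\,dz=\int_y^{y+a_i}\big(\Psi(z+1)-\Psi(z)\big)\,dz.
\]
The right side is $a_i+O(|u(x)|^\infty)$, by Proposition \ref{p2}. The left side is an average of $t\circ f_i-t$ over a bounded time interval starting at $x$. The time derivative of $t\circ f_i-t$ is $e^{\zeta_{f_i}}-1=O(|u|^\infty)$, and the last assertion follows.
\end{proof}

\begin{lemma}\label{l4}
On $J$ we have $D^k(\ell(f_i)-a_iV)=O(|u|^\infty)$ for all $i$ and $k$.
\end{lemma}

\begin{proof}
Write $g=f_i$ and $a=a_i$. If $g=\id$ on $J$ there is nothing to prove, so assume that $g$ has no fixed point in $J$. The function $F=g-\exp(aV)$ is smooth on $I$ with uniform bounds, and it is $O(|u|^\infty)$ on $J$ by Lemma \ref{l3}. By Lemma \ref{lint}, all its derivatives are $O(|u|^\infty)$ on $J$. Hence
\[
\frac{g-\id}{V}=\int_0^aD\exp(rV)\,dr+\frac FV
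\]
has bounded derivatives of all orders on $J$, and so does $v=(g-\id)/V-aw_g$. Moreover,
\[
\cL_gv=(t\circ g-t)-a\,\cL_gw_g=O(|u|^\infty).
\]
Lemma \ref{l2}, applied to $g$ with $\mu=|u|$, gives $v=O(|u|^\infty)$. So $\ell(g)-aV=Vv/w_g=O(|u|^\infty)$. The derivatives are again controlled by Lemma \ref{lint}.
\end{proof}

\head{Proof of Proposition \ref{p3}.} Let $\LL=(\ell(f_1),\dots,\ell(f_d))$. On $J$, define $\YY_\ff$ as the orthogonal projection of $\LL$ on the line spanned by $\ba=(a_1,\dots,a_d)$. Outside $U$, put $\YY_\ff=0$. By Lemma \ref{l4}, every derivative of $\YY_\ff-\LL$ is $O(\operatorname{dist}(\cdot,I\setminus U)^\infty)$ on $U$. So $\YY_\ff$ is smooth, with uniform bounds, and it has the same jets as $\LL$ outside $U$. It clearly belongs to $\cV$.

On $J$ we have $\YY_\ff=mV\ba$, where $m=|\ba|^{-2}\sum_ia_i\ell(f_i)/V$. All the terms of this sum are nonnegative, and the one of index $j$ is $1$. So $m\ge1/d$. By Lemma \ref{l4}, $m-1$ and all its derivatives are $O(|u|^\infty)$. If $\epsilon$ is the sign of $V$ on $J$, then
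\[
\tau=\epsilon\,\ba/|\ba|,\qquad Y=\epsilon|\ba|mV,\qquad 1\le|\ba|\le\sqrt d.
\]
Now (a) and (b) follow from Lemma \ref{l3}, with $\Phi=\epsilon\Phi_0/|\ba|$.

By (b), $\gamma\cdot\tau$ has the sign of $f^\gamma(x)-x$ for $x\in J$ and $\gamma\in\Z^d$. This determines $\tau$, so $\YY_\ff=(\tau\cdot\LL)\tau$ does not depend on the choice of $j$.

It remains to check continuity. Let $\ff^{(n)}\to\ff$ in $\cC$. In view of the uniform bounds, it suffices to prove pointwise convergence of the fields. If $x\notin U$, it follows from $|\YY_{\ff^{(n)}}(x)|\le|\LL^{(n)}(x)|\to0$. If $x\in U$, let $\tau'$ be a limit point of the directions at $x$. For every $\gamma\in\Z^d$, the inequality $\gamma\cdot\tau>0$ implies $\gamma\cdot\tau'\ge0$. Hence $\tau'=\tau$, and the fields converge at $x$. \qed

\section{Proof of Proposition \ref{p1}}\label{s5}

\subsection{Resonant and non-resonant directions}\label{s51}

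Let $\mathcal P$ contain one vector from each pair $\pm p$ of primitive vectors of $\Z^d$. For $p\in\mathcal P$, fix $n_p\in\Z^d$ with $n_p\cdot p=1$ and $|n_p|\le C|p|$. To get the bound, suppose that $|p_1|$ is the largest entry, and subtract multiples of the vectors $p_1e_i-p_ie_1$ from any solution. For a unit vector $\tau$ and $\Lambda\ge\Lambda_0$, set
\[
\sigma_p(\tau,\Lambda)=\max\big\{\Lambda^{-d}|p|,\ \Lambda^{3d}\,|\tau-(n_p\cdot\tau)p|\big\}.
\]
For $\gamma\in\Z^d$, let $O_\gamma$ be the open set of pairs $(\tau,\Lambda)$ such that
\[
|\gamma|<2\Lambda,\qquad \Lambda^{-6d}<|\gamma\cdot\tau|<\Lambda^{-1}.
\]

\begin{lemma}\label{l5}
If $\Lambda_0=\Lambda_0(d)$ is large, the sets $\{\sigma_p\le4\}$ are pairwise disjoint, and every pair $(\tau,\Lambda)$ belongs to some $O_\gamma$ or to some $\{\sigma_p\le1\}$.
\end{lemma}

\begin{proof}
The sine of the angle between two distinct rational lines $\R p$ and $\R p'$ is at least $1/(|p||p'|)$. If $\sigma_p$ and $\sigma_{p'}$ are at most $4$, this is at least $\Lambda^{-2d}/16$, whereas $\tau$ is within $4\Lambda^{-3d}$ of both lines. This is impossible for large $\Lambda$.

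Suppose now that $(\tau,\Lambda)$ is in no $O_\gamma$, and let $|\tau_j|$ be the largest entry of $\tau$. For $i\ne j$, Dirichlet's theorem gives integers $1\le q_i\le\Lambda$ and $|r_i|\le q_i$ with $|q_i\tau_i-r_i\tau_j|<1/\Lambda$. By assumption this quantity is at most $\Lambda^{-6d}$. So $\tau$ is within $\sqrt d\,\Lambda^{-6d}$ of a line $\R p$ with $|p|\le\sqrt d\,\Lambda^{d-1}\le\Lambda^d$. The linear map $y\mapsto y-(n_p\cdot y)p$ vanishes on that line and has norm at most $C\Lambda^{2d}$. Hence $\sigma_p\le1$.
\end{proof}

Choose a continuous partition of unity on $S^{d-1}\times[\Lambda_0,\infty)$ subordinate to the open cover formed by the sets $O_\gamma$ and the set $\bigcup_p\{\sigma_p<2\}$. Let $\lambda_\gamma$ be the function attached to $O_\gamma$. Define also
\[
b_p=\varrho(\sigma_p-2),\qquad \theta=\tau+\sum_{p\in\mathcal P}\varrho(\sigma_p-3)\big((n_p\cdot\tau)p-\tau\big).
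\]
These are continuous functions of $(\tau,\Lambda)$, with the following properties:
\begin{itemize}
\item at most one $b_p$ is nonzero, and $\sum_\gamma\lambda_\gamma=1$ unless some $b_p$ equals $1$;
\item $\theta$ is odd in $\tau$, and $|\theta-\tau|\le4\Lambda^{-3d}\le1$;
\item if $\sigma_p\le3$, in particular if $b_p>0$, then $\theta=cp$ with $c=n_p\cdot\tau$, and $|c||p|\le2$.
\end{itemize}

Let $\Theta_\Lambda(y)=|y|\,\theta(y/|y|,\Lambda)$ and $\Theta_\Lambda(0)=0$. For $\YY\in\cV$ put $\YY^\Lambda=\Theta_\Lambda\circ\YY$. By Lemma \ref{lflat} of the Appendix, $\YY^\Lambda\in\cV$ and $D^k\YY^\Lambda=\Theta_\Lambda\circ D^k\YY$. So $\YY^\Lambda$ depends continuously on $(\YY,\Lambda)$, and
\begin{equation}\label{round}
|D^k(\YY^\Lambda-\YY)|\le4\Lambda^{-3d}|D^k\YY|.
\end{equation}
Together with Proposition \ref{p3}, this proves (i).

\subsection{Construction of the commuting maps}\label{s52}

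Let $\ff\in\cD^d$ and $\YY\in\cV$ be arbitrary. We do not assume that the $f_i$ commute. Put
\[
\chi=1-\varrho(\Lambda^2|\YY|^2-1),\qquad E_\gamma=f^\gamma-\exp(\gamma\cdot\YY).
\]
The function $\chi$ is $0$ where $|\YY|\le1/\Lambda$, and it is $1$ where $|\YY|\ge2/\Lambda$.

\begin{definition}
The triple $(\ff,\YY,\Lambda)$ belongs to $\cA$ if the following holds. For every component $J$ of $\{\YY\neq0\}$, with direction $\tau$, and every $p$ with $\sigma_p(\tau,\Lambda)\le3$, the function $\exp(n_p\cdot\YY)+\chi E_{n_p}$ has positive derivative on $J$.
\end{definition}

The set $\cA$ is open. Indeed, consider a convergent sequence of triples for which the condition fails. It fails at points where $|\YY|\ge1/\Lambda$, and only finitely many $p$ are involved. Passing to a subsequence, it fails for the limit.

Let $(\ff,\YY,\Lambda)\in\cA$ and $s\in[0,1]$. We define $R=(R_1,\dots,R_d)$ to be the identity on the zeros of $\YY$. On a component $J$, where $\YY=\tau Y$, we evaluate $\theta,b_p,\lambda_\gamma$ at $(\tau,\Lambda)$, and consider the field
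\[
Z=Y+s\chi\sum_\gamma\lambda_\gamma\frac{E_\gamma}{\gamma\cdot\tau}.
\]
It coincides with $Y$ near the ends of $J$. If all the $b_p$ vanish, we set
\begin{equation}\label{flowcase}
R_i=\exp(\theta_iZ).
\end{equation}
If $b=b_p>0$, so that $\theta=cp$, we set
\begin{equation}\label{cyccase}
h=(1-b)\exp(cZ)+b\big(\exp(cY)+s\chi E_{n_p}\big),\qquad R_i=h^{p_i}.
\end{equation}
By the definition of $\cA$, the map $h$ is a convex combination of increasing diffeomorphisms of $\overline J$, so it is one as well. In both cases the $R_i$ are commuting diffeomorphisms of $\overline J$. The two formulas agree when $\sigma_p\le3$ and $b_p=0$.

\begin{lemma}\label{l6}
The map $R$ sends $\cA\times[0,1]$ continuously to $\cC$, and it satisfies (ii).
\end{lemma}

\begin{proof}
If $s=0$, both formulas give $R_i=\exp(\theta_iY)$, that is, $R=\exp\YY^\Lambda$. Let $s$ be arbitrary, and suppose that $|\YY(x)|<e^{-4\|D\YY\|_0}/\Lambda$. Then $\chi$ vanishes along the $Y$-orbit of $x$ for times in $[-4,4]$, and $R=\exp\YY^\Lambda$ at $x$ as well. This proves (ii). It also shows that, near a zero of $\YY$, the map $R$ is smooth and depends continuously on the data.

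Near a point of a component $J$, formulas \eqref{flowcase} and \eqref{cyccase} only involve the values of $Z$ and $h$ on a compact subinterval of $J$. For nearby data, this subinterval still lies in one component, whose direction is close to $\tau$. On it, $Z$ and $h$ depend continuously on the data in the $C^\infty$ topology, and therefore so does $R$ near the given point.
\end{proof}

\subsection{Estimates on the approximation}\label{s53}

It remains to prove (iii). Let $\ff$ vary in a compact set $\cK\subset\cC$, let $\YY=\YY_\ff$ and $s=1$, and let $\Lambda$ be large in terms of $\cK$. Fix a component $J$, and take $t$, $\tau$, $Y$ and $\Phi$ from Proposition \ref{p3}. Put
\[
\varphi^a=\Phi^{-1}(\Phi+a),\qquad X=1/\partial\Phi.
\]
Then $(\varphi^a)$ is the flow of the field $XY$, and $f^\gamma=\varphi^{\gamma\cdot\tau}$ on $J$. By Proposition \ref{p3}(b), the norms $[\cdot]_k$ are equivalent to the $C^k$ norms in the coordinate $\Phi$.

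\begin{lemma}\label{l7}
Suppose that $|\gamma|\le C\Lambda^d$ and that $a=\gamma\cdot\tau$ satisfies $|a|\le2$. Then for all $k$ and $N$,
\begin{gather}
[E_\gamma/Y-a(X-1)]_k\le C_ka^2,\label{e1}\\
\partial^k(E_\gamma/Y)=O(\Lambda^dY^\infty),\label{e2}\\
[(1-\chi)E_\gamma/Y]_k\le C_{k,N}\Lambda^{-N}.\label{e3}
\end{gather}
\end{lemma}

\begin{proof}
For $|a|\le3$, the functions $(\varphi^a-\id)/Y$ and $(\exp(aY)-\id)/Y$ have bounded derivatives of all orders in $(a,t)$. At $a=0$ they vanish, and their derivatives in $a$ are $X$ and $1$. This gives \eqref{e1}.

Write $f^\gamma$ as a product of at most $C\Lambda^d$ maps $f_i^{\pm1}$. Since these commute, we can order them so that the partial sums of the corresponding numbers $\pm\tau_i$ stay in $[-2,2]$. The intermediate points are then a bounded time away from the initial one. Applying Proposition \ref{p3}(a) at each step, we get $t\circ f^\gamma-t-a=O(\Lambda^dY^\infty)$. This is \eqref{e2} for $k=0$, and Lemma \ref{lint} applied to $\Lambda^{-d}E_\gamma/Y$ gives the other cases.

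Finally, $[\chi]_k\le C_k$ by \eqref{time}, and $Y\le2/\Lambda$ on the support of $1-\chi$. So \eqref{e3} follows from \eqref{e2}.
\end{proof}

If $\sigma_p\le3$, the lemma applies to $\gamma=n_p$, and
\begin{equation}\label{cut}
\exp(cY)+\chi E_{n_p}=\varphi^c-(1-\chi)E_{n_p}.
\end{equation}
Since $\partial\varphi^c\ge Y/C$, estimate \eqref{e3} shows that this function has positive derivative for large $\Lambda$. Hence $(\ff,\YY_\ff,\Lambda)\in\cA$.

\begin{lemma}\label{l8}
On $J$ we have
\[
[R_i-f_i]_k\le C_k\Lambda^{-1},\qquad R_i-\exp(\theta_iY)=O(\Lambda^{8d}Y^\infty).
\]
\end{lemma}

\begin{proof}
For $|a|\le2$, say that a map $g$ is $\eps$-close to $\varphi^a$ if $[\Phi\circ g-\Phi-a]_k\le C_k\eps$ for all $k$. For $|z|\le1$, the function $(\varphi^{a+z}-\varphi^a)/Y$ has bounded derivatives of all orders in $(z,t)$, and its derivative in $z$ is bounded below. So for small $\eps$, closeness is equivalent to the bounds $[(g-\varphi^a)/Y]_k\le C_k\eps$. In particular it is preserved by convex combinations.

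Assume first that no $b_p$ equals $1$. Then $\sum\lambda_\gamma=1$, and each $\gamma$ in this sum satisfies $\Lambda^{-6d}<|\gamma\cdot\tau|<\Lambda^{-1}$. By Lemma \ref{l7},
\[
[Z/Y-X]_k\le C_k\Lambda^{-1},\qquad Z/Y-1=O(\Lambda^{7d}Y^\infty).
\]
We integrate these bounds in the time coordinate, using Gronwall's lemma for the first one. For $|a|\le2$ we obtain
\begin{equation}\label{flowest}
\exp(aZ)\text{ is }\tfrac{|a|}{\Lambda}\text{-close to }\varphi^a,\qquad \exp(aZ)-\exp(aY)=O(\Lambda^{7d}Y^\infty).
\end{equation}
Since $f_i=\varphi^{\tau_i}$ and $|\theta-\tau|\le4\Lambda^{-3d}$, this proves the lemma in case \eqref{flowcase}.

Consider now case \eqref{cyccase}. Here $|p|\le3\Lambda^d$ and $|c|\le2/|p|$. We use \eqref{flowest} for the first term of $h$, which is absent if $b=1$, and \eqref{cut}, \eqref{e2}, \eqref{e3} for the second. We find that
\[
h\text{ is }\tfrac{1}{|p|\Lambda}\text{-close to }\varphi^c,\qquad h-\exp(cY)=O(\Lambda^{7d}Y^\infty).
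\]
By Lemma \ref{lit} of the Appendix, applied in the coordinate $\Phi$, the map $h^m$ is $\Lambda^{-1}$-close to $\varphi^{mc}$ for $|m|\le|p|$. Taking $m=p_i$ gives the first estimate, because $p_ic=\theta_i$. It also shows that the points $h^m(x)$ are a bounded time away from $x$. So we can add the estimates $t\circ h-t-c=O(\Lambda^{7d}Y^\infty)$ along $|p_i|$ iterates, and the second estimate follows.
\end{proof}

\head{End of the proof of Proposition \ref{p1}.} Consider the smooth function
\[
F=(R_i-f_i)-(\exp Y_i^\Lambda-\exp Y_i)
\]
on $I$. By \eqref{round}, the second bracket is bounded by $C_k\Lambda^{-3d}$ in $C^k$. On $J$, Lemma \ref{l8} and Proposition \ref{p3}(a) give
\[
[F]_k\le C_k\Lambda^{-1},\qquad F=O(\Lambda^{8d}Y^\infty).
\]
Lemma \ref{lint}, with $\eps=1/\Lambda$ and $A=8d$, yields $|D^kF|\le C_k\Lambda^{-1/2}$ on $J$. The constants do not depend on $J$, and $F$ vanishes outside $U$. Hence $\|F\|_k\le C_k\Lambda^{-1/2}$, which proves (iii). \qed

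\section{Appendix}

We collect here the auxiliary lemmas used above. The first one shows that any polynomial gain in the time coordinate survives the return to the coordinate $x$.

\begin{lemma}\label{lint}
Let $Y\in\cX$, let $J$ be a component of $\{Y\ne0\}$, let $A\ge0$ be fixed, and let $0<\eps\le1$. If $[F]_k\le C_k\eps$ for all $k$ and $F=O(\eps^{-A}|Y|^\infty)$, then $\partial^kF$ and $D^kF$ are $O(\eps^{1/2}|Y|^\infty)$ for all $k$.
\end{lemma}

\begin{proof}
Take the geometric mean of the two bounds on $|F|$, with weight $1/(2A+2)$ on the second. This gives $F=O(\eps^{1/2}|Y|^\infty)$. On a time interval of length one, Hadamard's inequality gives $|\partial^kF|\le C_k(\sup|F|)^{1/2}[F]_{2k}^{1/2}$, where the supremum is over that interval. This proves the claim for $\partial^kF$, and the claim for $D^kF$ follows from \eqref{time}.
\end{proof}

\begin{lemma}\label{lit}
Let $g(y)=y+c+e(y)$ on $\R$, with $\|e\|_k\le C_k\eps/M$ for all $k$, where $M\ge1$. If $\eps$ is small, then $\|g^m-\id-mc\|_k\le C'_k\eps$ for $|m|\le M$.
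\end{lemma}

\begin{proof}
For $m\ge0$ we have $g^m-\id-mc=\sum_{l<m}e\circ g^l$ and $\log Dg^m=\sum_{l<m}\log(1+De)\circ g^l$. By induction on $k$, the second identity bounds the derivatives of $g^m$ of orders $1,\dots,k$, uniformly for $m\le M$. The first identity then gives the estimate. The map $g^{-1}$ satisfies the same assumptions, with $-c$ in place of $c$.
\end{proof}

\begin{lemma}\label{lflat}
Let $\YY\in\cV$, and let $K$ be the set of points where $\YY$ is flat. On each component of $I\setminus K$, the values of $\YY$ lie in a single line through $0$. If $\Theta:\R^d\to\R^d$ is continuous and $\Theta(ry)=r\Theta(y)$ for all $r\in\R$, then $\Theta\circ\YY\in\cV$ and $D^k(\Theta\circ\YY)=\Theta\circ D^k\YY$.
\end{lemma}

\begin{proof}
Where $\YY\ne0$, the vector $D\YY$ is parallel to $\YY$, so the line $\R\YY$ is locally constant. At a zero $x_0$ of finite order $k$, the function $\YY(x)/(x-x_0)^k$ is continuous and nonzero, so the line is the same on both sides. This proves the first claim, and the formula for the derivatives outside $K$. The functions $\Theta\circ D^k\YY$ are continuous and are $O(\operatorname{dist}(\cdot,K)^2)$, so the formula holds on $K$ too. Finally, the first derivative of $\Theta\circ\YY$ is parallel to $\Theta\circ\YY$ wherever the latter is nonzero.
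\end{proof}

\begin{lemma}\label{lV}
The space $\cV$ is an absolute retract.
\end{lemma}

\begin{proof}
Being a cone, $\cV$ is contractible. We check Hanner's criterion in $\cX^d$. Fix $n$, and for $0\le k\le n$ let $I_k=I\cap[\frac{k-1}n,\frac{k+1}n]$. Let $(\phi_k)$ be a smooth partition of unity, with $\phi_k$ supported in $I_k$ and $\|\phi_k\|_r\le C_rn^r$. For $\YY\in\cX^d$ put
\[
m_k=2^n\min_{I_k}\sum_{l\le n}|D^l\YY|,\qquad \beta_k=1-\varrho(m_k-1),\qquad \alpha_k=1-\varrho(m_k-2).
\]
When $m_k>0$, define the symmetric matrices
\[
\Pi_k=\frac{\int_{I_k}\YY\YY^T}{\int_{I_k}|\YY|^2},\qquad \widetilde\Pi_k=\beta_{k-1}\widetilde\Pi_{k-1}+(1-\beta_{k-1})\Pi_k.
\]
Here $\beta_{-1}=0$, and a term with zero coefficient is omitted. These matrices are continuous in $\YY$ on $\{m_k>0\}$.

Let $\cO_n$ be the open set of those $\YY$ for which the largest eigenvalue of $\widetilde\Pi_k$ is simple whenever $m_k\ge2$. Let $P_k$ be the corresponding eigenprojection, and set
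\[
R_n(\YY)=\sum_k\alpha_k\phi_kP_k\YY.
\]
This map is continuous on $\cO_n$. If $\alpha_{k-1}$ and $\alpha_k$ are both nonzero, then $\beta_{k-1}=1$, so $P_k=P_{k-1}$. Thus $R_n(\YY)$ takes its values in a single line on each interval $[\frac{k-1}n,\frac kn]$, and $R_n(\YY)\in\cV$.

Suppose now that $\YY\in\cV$. If $m_k>0$, then $I_k$ contains no flat point. By Lemma \ref{lflat}, $\Pi_k$ is the projection on the line that contains $\YY(I_k)$, and $\widetilde\Pi_k=\Pi_k$ by induction. So $\YY\in\cO_n$ and $R_n(\YY)=(\sum_k\alpha_k\phi_k)\YY$. Since $\cV$ is stable under multiplication by smooth functions, the segment from $\YY$ to $R_n(\YY)$ lies in $\cV$.

It remains to see that this segment is short. If $\alpha_k<1$, the derivatives of $\YY$ of order at most $n$ are bounded by $3\cdot2^{-n}$ at some point of $I_k$. For $n\ge2r$, Taylor's formula gives
\[
\|\YY\|_{C^r(I_k)}\le C_r\big(2^{-n}+n^{-r-1}\|\YY\|_{2r+1}\big).
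\]
Hence $\|R_n(\YY)-\YY\|_r\le C_r/n$, uniformly on compact subsets of $\cV$.
\end{proof}

\end{document}
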